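\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ve}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title{The minimal discrepancy of lacunary sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $(n_k)_{k\ge1}$ is a lacunary sequence, then the discrepancy $D_N$ of $(\{n_kx\})_{k\ge1}$ obeys a law of the iterated logarithm for almost all $x$. A problem going back to Korobov asks how small $D_N$ can be for the best choice of $x$. We prove that for almost every lacunary sequence of integers, in a natural random model, the answer is $(\log N)^{3/2+o(1)}/N$: this order is reached on a set of $x$ of Hausdorff dimension one, and no $x$ has a smaller exponent. The upper bound holds under a three-term Diophantine condition, which is satisfied by $n_k=\theta^k$ for all $\theta>1$ outside a set of dimension zero. We also show that for a residual set of $\theta$ no sequence $(\{\theta^kx\})_{k\ge1}$ has an exponent below $3/2$. In particular, none of these sequences has low discrepancy.
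\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $(n_k)_{k\ge1}$ be a sequence of positive real numbers which satisfies the Hadamard gap condition
\begin{equation}\label{had}
n_{k+1}/n_k\ge q>1,\qquad k\ge1 .
\end{equation}
For typical $x$ the fractional parts $\{n_kx\}$ resemble independent random variables. This is visible in their discrepancy
$$
D_N(x)=\sup_{0\le a\le b\le1}\left|\frac1N\sum_{k=1}^N\one_{[a,b]}(\{n_kx\})-(b-a)\right| .
$$
For integer sequences Philipp~\cite{phil} proved that the limsup of $ND_N(x)/\sqrt{N\log\log N}$ is positive and finite almost everywhere. Fukuyama~\cite{fuku} evaluated it for geometric progressions, and Aistleitner and Fukuyama~\cite{af} investigated how small it can be made by a suitable choice of $(n_k)_{k\ge1}$. A survey of the subject is~\cite{abt}.\\

In these results only a constant is at stake, since $x$ is typical. If we are allowed to choose $x$, then the order of magnitude itself is in question. Korobov~\cite{kor} asked in 1955 for the smallest possible order of $D_N(x)$ when $n_k=b^k$ with an integer $b\ge2$. By Schmidt's theorem~\cite{schm}, every infinite sequence has discrepancy $\gg(\log N)/N$ for infinitely many $N$; sequences with discrepancy $O((\log N)/N)$ are said to have \emph{low discrepancy}. Levin~\cite{lev99} constructed $x$ with $ND_N(x)=O((\log N)^2)$, and Hofer and Larcher~\cite{hl} showed that in base $2$ this is the true order for his number. See also the discussion in~\cite{abss}.

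Levin's construction depends on the fact that multiplication by $b$ shifts digits. For $n_k=\theta^k$ with an arbitrary real $\theta>1$ he constructed $x$ with $ND_N(x)=O(N^{1/2}(\log N)^{3/2})$, see~\cite{lev75}. For general lacunary sequences there are dilates with small gaps~\cite{stef}, but we know of no earlier discrepancy bound $ND_N(x)=O(N^{1/2-\ve})$ for a typical lacunary sequence or a typical ratio $\theta$.\\

In this paper we find the optimal power of $\log N$ for typical lacunary sequences. It lies halfway between the exponents of Schmidt and Levin. We say that $(n_k)_{k\ge1}$ satisfies \emph{condition} $\mathbf T$ if for every $B>0$ there is an $A>0$ such that
$$
|h_1n_{k_1}+h_2n_{k_2}+h_3n_{k_3}|\ge n_{k_1}k_1^{-A}
$$
whenever $k_1<k_2<k_3$, the index $k_1$ is sufficiently large, and $h_1,h_2,h_3$ are integers with $0<\max|h_i|\le k_1^B$.

\begin{theorem}\label{th1}
Assume \eqref{had} and condition $\mathbf T$. Then the set of $x\in[0,1]$ for which
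\begin{equation}\label{upper}
ND_N(x)=O\big((\log N)^{3/2}(\log\log N)^{10}\big)
\end{equation}
has Hausdorff dimension one.
\end{theorem}

The next theorem shows that condition $\mathbf T$ is typical and that the exponent $3/2$ is best possible, even if we ask for just one value of $x$.

\begin{theorem}\label{th2}
Choose the integers $n_k\in[4^k,2\cdot4^k)$ independently and uniformly at random. Then almost surely condition $\mathbf T$ holds, and for every real $x$ we have
$$
\limsup_{N\to\infty}\frac{ND_N(x)}{(\log N)^{3/2}(\log\log N)^{-3}}\ge c,
$$
where $c>0$ is an absolute constant.
\end{theorem}

We turn to geometric progressions. By a \emph{trinomial} we mean a nonzero integer polynomial $h_1+h_2X^m+h_3X^n$ with $0<m<n$; some of the $h_i$ may vanish.

\begin{theorem}\label{th3}
The sequence $n_k=\theta^k$ satisfies condition $\mathbf T$, and hence the conclusion of Theorem~\ref{th1}, for all $\theta>1$ outside a set of Hausdorff dimension zero. It does so for every algebraic $\theta>1$ which is not a root of a trinomial.
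\end{theorem}

\begin{theorem}\label{th4}
For $n_k=\theta^k$ let $E_\theta$ be the set of real $x$ for which
$$
ND_N(x)=O\big((\log N)^{3/2}(\log\log N)^{-6}\big).
$$
If $\theta>1$ is algebraic, then $E_\theta$ has Hausdorff dimension zero. For a residual set of $\theta>1$ the set $E_\theta$ is empty.
\end{theorem}

For example, $\theta=2+2\cos(2\pi/7)$ has three positive conjugates, so by Descartes' rule it is not a root of a trinomial. For this $\theta$ the set of $x$ with $ND_N(x)=O((\log N)^a)$ has dimension zero if $a<3/2$ and dimension one if $a>3/2$.\\

The exponent $3/2$ is known from problems on colouring or thinning a point set. Nikolov~\cite{nik} and Wei~\cite{wei} proved the upper and the lower bound of this order in the planar Tusn\'ady problem, and Lei~\cite{lei} found the same order for online two-sample thinning. Our proof of Theorem~\ref{th2} reveals points digit by digit, as Wei's proof does. In Theorem~\ref{th1} we bias new points against the Haar coefficients of the old ones. This idea was introduced for independent points by Dwivedi, Feldheim, Gurel-Gurevich and Ramdas~\cite{dfgr}.

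The difficulty in our setting is that $x$ may supply only $O(1)$ new binary digits per point, while $\log_2N$ digits of each point matter. Thus the points cannot be biased one at a time. We bias about $\log N$ of them at once by a nonnegative polynomial, and we show that its nonlinear terms cancel because the bias is itself a martingale. For this, independence of triples is enough. Theorem~\ref{th4} rests on an entropy decrement argument in the spirit of Tao~\cite{tao}.\\

We have not optimized the powers of $\log\log N$. Condition $\mathbf T$ fails for integer bases, so Korobov's original question is not settled here. Our methods also leave the following questions unanswered.
\begin{itemize}
\item \emph{Open problem 1:} Does Theorem~\ref{th1} hold without condition $\mathbf T$?
\item \emph{Open problem 2:} Is $E_\theta$ empty for Lebesgue almost all $\theta>1$?
\item \emph{Open problem 3:} Can the factors $\log\log N$ in Theorems~\ref{th1} and~\ref{th2} be removed?
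\end{itemize}

\section{Auxiliary results}

We collect six lemmas and then prove them. The first three serve the upper bound and the others the lower bounds. From now on
$$
N=2^L,\qquad \LL=\log L,\qquad s_0=20\log_2L,
$$
where $L$ is a sufficiently large power of two. Lebesgue measure is denoted by $\lambda$. A dyadic interval $I$ has \emph{level} $j$ if $|I|=2^{-j}$. The Haar function $h_I$ equals $1$ on the left half of $I$, $-1$ on the right half, and $0$ elsewhere.

\begin{lemma}\label{lpoly}
Let $1\le d\le\ell/2$. There is a multilinear polynomial $R$ in $\ell$ variables, of degree at most $2d$, such that $0\le R\le2\ell^d$ on $[-1,1]^\ell$, the constant term is $1$, and every linear coefficient equals $\alpha=\sqrt{d(\ell-d+1)}/\ell$.
\end{lemma}

Put $\cX=\{0,1/N,\dots,(N-1)/N\}$. Norms and inner products of functions on $\cX$ refer to the uniform probability measure.

\begin{lemma}\label{lmart}
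Let $0=g_0,g_1,\dots,g_m=g$ be a martingale whose values are functions $\cX\to[-1,1]$. Assume that $\|g_u-g_{u-1}\|_1\le\beta_u$, with constants satisfying $\sum\beta_u^2\le\beta^2$. Let $2\le n\le\ell$, and let $\pi$ be a fixed measure on $\cX^n$ whose two-dimensional marginals are at most twice the uniform distribution. Let $Q$ be multilinear with $|Q|\le K$ on $[-1,1]^n$. Then for $v>0$, with probability at least $1-2e^{-v^2/2}$,
$$
\left|\int\big(Q(g(y_1),\dots,g(y_n))-Q(0)\big)\,d\pi(y)\right|\le2K\ell\beta v+K\ell^2\beta^2 .
$$
\end{lemma}

For the next lemma assume \eqref{had} and $\mathbf T$. Let $A$ correspond to $B=22$, and let $\ell=C_0L$, where $C_0$ is any integer so large that $q^\ell\ge N^{A+12}$. Constants may depend on the sequence and on $C_0$. Let $\cE_m$ be the $\sigma$-field generated by the dyadic intervals whose length lies in $(1/(2n_m),1/n_m]$. Define
$$
z_k(x)=\lfloor N\{n_kx'\}\rfloor/N\in\cX,
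$$
where $x'$ is the left endpoint of the atom of $\cE_{k+\ell}$ containing $x$. Then $z_k$ is $\cE_{k+\ell}$-measurable. Since $|n_kx-n_kx'|\le q^{-\ell}$, it is within $2/N$ of $n_kx$ modulo one.

Given a set $G$ of consecutive indices and $k\in G$, let $r_k$ be the number of $k'\in G$, $k'<k$, for which $z_{k'}$ and $z_k$ lie in the same dyadic interval of level $s_0$. For $I$ of level less than $s_0$ put $X_I=\sum_{k\in G}h_I(z_k)$ and $b_I=\max(1,\sqrt{L|I|})$.

\begin{lemma}\label{lind}
Let $m\ge\sqrt N$, and let $G\subset[m+\ell,N]$ consist of between $\ell$ and $5\ell$ consecutive indices. Let $P$ be normalized Lebesgue measure on an atom of $\cE_m$.
\begin{enumerate}
\item[(a)] Any three of the $z_k$, $k\in G$, take any three prescribed values with probability $N^{-3}+O(N^{-10})$.
\item[(b)] The atoms of $\cE_m$ fall into at most $N^{60\ell}$ classes such that, for two atoms of one class, the laws of $(z_k)_{k\in G}$ are within $N^{-10}$ in total variation.
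\item[(c)] For some $c>0$ and all $v\ge0$, $k\in G$, $y\in\cX$ we have
$$
P(r_k\ge v\mid z_k=y)\ll e^{-cv/\LL},\qquad P(|X_I|\ge v)\ll e^{-cv/(\LL b_I)} .
$$
\end{enumerate}
\end{lemma}

We call points $y_1,\dots,y_N$ modulo one \emph{$\Delta$-uniform} if
$$
\big|\#\{k\in B:y_k\in J\}-|B||J|\big|\le\Delta
$$
for all intervals $B$ of indices and all arcs $J$. If $nD_n(x)\le\Delta/2$ for all $n\le m$, then any $N$ consecutive terms of $(n_kx)_{k\le m}$ are $\Delta$-uniform. Moving each point by at most $1/N$ increases $\Delta$ by at most $2$.

A \emph{shift} consists of a cyclic translation of the $N$ indices and a translation of the circle. Once a shift is given, dyadic intervals of indices and dyadic arcs are understood to be translated by it. Let $M\le L$ be a power of two and $L/8<j\le L/4$. A \emph{$j$-box} is the product of a dyadic interval of $M2^j$ indices and a dyadic arc of level $j$. Let $\sigma_j$ be the average of $|S-M|$ over the $N/M$ $j$-boxes, where $S$ is the number of pairs $(k,y_k)$ in the box.

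\begin{lemma}\label{lbox}
Let $y_1,\dots,y_N$ be $\Delta$-uniform, where $1\le\Delta\le L^2$. Then the mean of $\sum_{L/8<j\le L/4}\sigma_j$ over all shifts is $O(\Delta\LL^3)$, with an absolute constant.
\end{lemma}

We write $H$ for Shannon entropy and $\KL$ for relative entropy.

\begin{lemma}\label{lanti}
Let $Q$ be a finite product of distributions $p_i$ on the nonnegative integers, let $V=\sum_i(1-\max_mp_i(m))$, and let $S$ be the sum of the coordinates. Then for every distribution $P$ and every $M\ge1$,
$$
V\ll1+\sqrt M\,E_P|S-M|+M\KL(P\|Q).
$$
\end{lemma}

\begin{lemma}\label{lrec}
Fix integers $a_0,\dots,a_d$ with $a_d\neq0$, and numbers $W,\eta>0$. Put $\Delta_N=L^{3/2}\LL^{-11/2}$. Consider a family of real sequences $(Y_k)_{k\le N}$ which are $\Delta_N$-uniform modulo one and satisfy
$$
|Y_1|,\dots,|Y_d|\le W,\qquad |a_0Y_k+\dots+a_dY_{k+d}|\le1/N\quad(k\le N-d).
$$
Assume that any two members differ by at least $1$ in some term. Then, for large $N$, the family has at most $e^{\eta N}$ members.
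\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lpoly}]
We square a sum of two consecutive Krawtchouk polynomials, a device familiar from coding theory~\cite{mrrw}. Let $e_i$ be the elementary symmetric polynomials, and let $R$ be the multilinear polynomial which agrees on $\{-1,1\}^\ell$ with
$$
\frac12\left(\binom{\ell}{d-1}^{-1/2}e_{d-1}+\binom{\ell}{d}^{-1/2}e_d\right)^2 .
$$
The bounds $0\le R\le2\binom\ell d$ extend from the vertices to the whole cube. By orthogonality of the monomials the constant term is $1$, and each linear coefficient is $\binom{\ell-1}{d-1}\binom{\ell}{d-1}^{-1/2}\binom{\ell}{d}^{-1/2}=\alpha$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmart}]
On the cube the first derivatives and the mixed second derivatives of $Q$ are bounded by $K$, and the pure second derivatives vanish. Apply Taylor's formula to the change of the integral when $g_{u-1}$ is replaced by $g_u$. The linear term is a martingale difference of modulus at most $2K\ell\beta_u$. The remainder is at most $K\ell^2\beta_u^2$, by the assumption on the marginals. Now use Azuma's inequality.
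\end{proof}

\begin{proof}[Proof of Lemma~\ref{lind}]
(a) If $0<\max|h_i|\le N^{11}$, then condition $\mathbf T$ gives $|\sum h_in_{k_i}|\ge N^{12}n_m$. So the corresponding Fourier coefficient of the law of $(\{n_{k_i}x\})_{i\le3}$ is $O(N^{-12})$. By the Erd\H os--Tur\'an--Koksma inequality~\cite{dt}, the probability of any box differs from its volume by $O(N^{-11})$. The event in question lies between two boxes with sides $1/N+O(q^{-\ell})$.

For the other two parts, note that on an atom of $\cE_{k-v}$ the variable $\{n_kx\}$ has density $1+O(q^{-v})$.

(b) Classify the atoms by the numbers $\lfloor N^{12}\{n_kx_0\}\rfloor$, $k\in G$, where $x_0$ is the left endpoint. The translation between two atoms of one class preserves $z_k$, unless $n_kx$ is within $O(N^{-12})$ of a multiple of $1/N$. This happens for some $k$ with probability $O(\ell N^{-11})$.

(c) Let $w=\lceil3s_0/\log_2q\rceil\ll\LL$. If $I$ has level at most $s_0$, then the union of the atoms of $\cE_{k+w}$ which meet $\{z_k\in I\}$ has conditional probability at most $3|I|$ given $\cE_{k-w}$. Likewise $P(z_k=y\mid\cE_{k-w})\le3/N$. If $r_k\ge2wn$, then among the indices counted by $r_k$ there are $n$ at distance at least $2w$ from each other and from $k$. Successive conditioning gives
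$$
P(r_k\ge2wn,\ z_k=y)\le\frac3N(15\ell2^{-s_0})^n\le\frac3Ne^{-n},
$$
and the first bound follows.

Let $h_k^+$ be the maximum of $h_I(z_k)$ on the atom of $\cE_{k+w}$ containing $x$. Given $\cE_{k-w}$, it has mean $O(q^{-w})$ and second moment $O(|I|)$. Thus $\exp(h_k^+/b_I)$ has conditional mean $1+O(1/L)$. Multiply these estimates within each residue class modulo $2w$, and combine the classes by H\"older's inequality. This gives $E_P\exp(X_I/(2wb_I))\ll1$. The same argument applies to $-X_I$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lbox}]
Let $\mu$ be the counting measure of the points $((k-1)/N,y_k)$ minus $N$ times Lebesgue measure. Put $F(u,y)=\mu([0,u)\times[0,y))$ on the unit square, and extend $F$ periodically. Then $\|F\|_\infty\le\Delta+1$. Let $\square_j$ be the mixed difference operator with steps $M2^j/N$ and $2^{-j}$. A randomly shifted $j$-box wraps around the boundary with probability at most $2N^{-1/8}$. Hence the mean of $\sigma_j$ is $\|\square_jF\|_1+O(\Delta N^{-1/8})$.

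Let $F_{i,i'}$ be the part of the Haar expansion of $F$ with levels $i$ and $i'$ in the two variables. The remaining terms depend on at most one variable and are annihilated by $\square_j$. The coefficient $\ip{F}{h_I\otimes h_{I'}}$ is the $\mu$-integral of a function which is supported on $I\times I'$ and bounded by $|I||I'|$. Therefore
\begin{equation}\label{triv}
\|F_{i,i'}\|_1=\sum_{I,I'}|\ip{F}{h_I\otimes h_{I'}}|\le\min\big(\Delta+1,\ 2N2^{-i-i'}\big).
\end{equation}
For a Haar sum $f$ of level $i$ we have $\|f(\cdot+t)-f\|_1\le4\min(1,2^i|t|)\|f\|_1$. Apply this in both variables and sum over $j$. With $\Sigma_m=\sum_{i+i'=m}\|F_{i,i'}\|_1$ and $m'=m-L+\log_2M$ we obtain
$$
\sum_j\|\square_jF\|_1\ll\sum_{m\ge0}(1+|m'|)\min(1,2^{m'})\,\Sigma_m .
$$
By \eqref{triv}, the terms with $|m-L|>10\log_2L$ contribute $O(1)$. It remains to prove $\Sigma_m\ll\Delta\LL$ for the other $m$.

We use a Riesz product, as in Hal\'asz~\cite{hal} and Temlyakov~\cite{tem}. Choose $f_i=\sum\pm h_I\otimes h_{I'}$ with levels $(i,m-i)$ such that $\ip{F}{f_i}=\|F_{i,m-i}\|_1$. Let $i$ run through one residue class modulo $s_0$. A product of at least two $f_i$, with extreme indices $i$ and $i+ns_0$, is again such a signed sum, with levels $(i+ns_0,m-i)$. So $\prod(1+f_i)$ is nonnegative and has integral one. By \eqref{triv}, the products of two or more factors contribute at most
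$$
(m+1)\sum_{n\ge1}2^{n}N2^{-m-ns_0}\ll1
$$
to its inner product with $F$. Thus the sum of $\|F_{i,m-i}\|_1$ over the class is $O(\Delta)$, and we sum over the $s_0$ classes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lanti}]
We may assume that $V$ is large. First let $V\le8M$. The Kolmogorov--Rogozin inequality~\cite{rog} states that $\max_mQ(S=m)\ll V^{-1/2}$. Hence the event $|S-M|\le c\sqrt V$ has $Q$-probability at most $1/4$, for a small absolute $c$. If its $P$-probability is at most $1/2$, then $E_P|S-M|\gg\sqrt V\gg V/\sqrt M$. Otherwise Pinsker's inequality gives $\KL(P\|Q)\ge1/8\gg V/M$.

Now let $V>8M$. Under $Q$ the expected number of nonzero coordinates is at least $V$, so $Q(S\le V/2)\le e^{-V/8}$ by Chernoff's bound. If $P(S\le V/2)\le1/2$, then $E_P|S-M|\gg V$. Otherwise $\KL(P\|Q)\ge V/16-\log2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lrec}]
Suppose that the family is larger, and let $Y$ be a uniformly random member, so that $H(Y)>\eta N$. Write $y_k=\{Y_k\}$. We will choose a small $\ve$, a large $A_1\ge2$ and a small $c_1$, in this order. Let $u=\lceil A_1\LL\rceil$, and let $M$ be the largest power of two not exceeding $c_1L/\LL^2$. Put $n=\lfloor L/(16u)\rfloor$ and $j_i=L/8+2ui$ for $0\le i\le n$. An \emph{$i$-block} is a dyadic interval of $2^{j_i}$ indices.

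For a given shift let $Z_k$ be the arc of level $L$ containing $y_k$, and let $H_i$ be the sum of $H((Z_k)_{k\in B})$ over all $i$-blocks $B$. By the recurrence, $d$ consecutive $Z_k$ leave $O(1)$ possibilities for the next one. Together with subadditivity this gives
\begin{equation}\label{budget}
0\le H_n\le\dots\le H_0\ll N .
\end{equation}

Extend the dyadic arcs periodically to the real line. There is a constant $K$ such that the intervals of level $j\le L$ containing $Y_{k-d},\dots,Y_{k-1}$ determine $Y_k$ up to an interval of length $K2^{-j}$. This leaves at most $K+2$ \emph{candidates} for the interval of level $j$ containing $Y_k$.

Let $i<n$ and $j_i<j\le j_i+u$. Let $m_k(r)$ be the number of $k'$ in the $i$-block of $k$ for which $y_{k'}$ is within $r$ of $y_k$ on the circle. Call $k$ \emph{exceptional} if $y_k$ is within $\ve2^{-j}$ of an endpoint of its arc of level $j$, or if
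$$
m_k((K+1)2^{-j})\ge2m_k(\ve2^{-j}).
$$
The values of $m_k$ which occur here lie between $1$ and $L^2$. By telescoping, for given $i$ and $k$ the last inequality holds for only $O(\LL\log(1/\ve))$ values of $j$.

Now choose the shift, $i$ and $j$ uniformly at random. If $A_1$ is large, then each index is exceptional with probability at most $3\ve$. By \eqref{budget}, Lemma~\ref{lbox} and Markov's inequality we can fix a choice for which the expected number of exceptional indices is at most $12\ve N$ and
\begin{equation}\label{choice}
H_i-H_{i+1}\ll N\LL/L,\qquad E\sigma_j\ll\Delta_N\LL^3/L=\sqrt L\,\LL^{-5/2}.
\end{equation}

For an $i$-block $B$ and an arc $I$ of level $j$ let $c_{B,I}=\#\{k\in B:y_k\in I\}$, and put $c_B=(c_{B,I})_I$. If $k$ is not exceptional, then the correct candidate is the unique one with the largest count. So $Y$ can be recovered from the vectors $c_B$, the first $d$ intervals, the set of exceptional indices and the correct candidates at those indices. The last three items have entropy $O(L+N\ve\log(1/\ve))$. For small $\ve$ it follows that
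$$
\sum_BH(c_B)\ge\eta N/2 .
$$
Order the arcs. Let $p_{B,I}$ be the conditional law of $c_{B,I}$ given $(c_{B,I'})_{I'<I}$, and let $v=v_{B,I}=1-\max_mp_{B,I}(m)$. Since $c_{B,I}\le L^2$, Fano's inequality gives
$$
H(p_{B,I})\le v\log(eL^2/v)\le v\log(eL^24^u)+4^{-u}.
$$
There are at most $N2^u$ pairs $(B,I)$, so the chain rule yields
\begin{equation}\label{vsum}
E\sum_{B,I}v_{B,I}\gg N/\LL .
\end{equation}

Consider a $j$-box $T\times I$. The interval $T$ is a union of $i$-blocks and is contained in an $(i+1)$-block. Let $P$ be the conditional law of $(c_{B,I})_{B\subset T}$ given all $c_{B,I'}$ with $B\subset T$ and $I'<I$. Let $Q$ be the product of the $p_{B,I}$, $B\subset T$. By the chain rule,
$$
E\sum_I\KL(P\|Q)=\sum_{B\subset T}H(c_B)-H\big((c_B)_{B\subset T}\big).
$$
The right-hand side is the relative entropy of a joint law with respect to the product of its marginals. It can only increase when $c_B$ is replaced by $(Z_k)_{k\in B}$, of which it is a function. Hence its sum over $T$ is at most $H_i-H_{i+1}$. Apply Lemma~\ref{lanti} to all $j$-boxes and use \eqref{choice} and \eqref{vsum}. We get
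$$
\frac N\LL\ll\frac NM+\frac{N\sqrt L}{\sqrt M\,\LL^{5/2}}+\frac{MN\LL}{L},
$$
with a constant independent of $c_1$. The first two terms are $o(N/\LL)$, and the third is at most $c_1N/\LL$. For small $c_1$ this is a contradiction.
\end{proof}

\section{Proofs}

\begin{proof}[Proof of Theorem~\ref{th1}]
Fix an atom of $\cE_{\sqrt N}$, and let $\lambda$ be normalized on it. In Steps 1--5 we construct a probability measure $\PP$ on this atom under which the points with $\sqrt N<k\le N$ are likely to have small discrepancy. The points are handled in groups. The Haar components of the random error of each group will be cancelled by biasing later groups, and finer components will be cancelled more slowly.\\

\emph{Step 1: Groups and densities.} Let $m_t=\sqrt N+\ell+5\ell(t-1)$, for those $t\ge1$ with $m_t+6\ell\le N$. Define sets of indices and $\sigma$-fields by
$$
G_t=(m_t,m_t+5\ell],\qquad G_t^\circ=(m_t+2\ell,m_t+3\ell],\qquad \cG_t=\cE_{m_t+4\ell},\qquad \cG_0=\cE_{\sqrt N}.
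$$
Lemma~\ref{lind} applies to $G_t$ on the atoms of $\cG_{t-1}=\cE_{m_t-\ell}$, and to $G_t^\circ$ on the atoms of $\cE_{m_t+\ell}$. We will define recursively $\cG_t$-measurable functions $\rho_t\ge0$ with $E_\lambda[\rho_t\mid\cE_{m_t+\ell}]=1$, and put $d\PP=\prod_t\rho_t\,d\lambda$. Expectation under $\PP$ is denoted by $\EE$.

The points $z_k$, $k\in G_t$, are $\cE_{m_t+6\ell}$-measurable, so the factors after $\rho_t$ do not affect their law. For any function $Y$ of these points we therefore have $\EE[Y\mid\cG_{t-1}]=E_P[\rho_tY]$, where $P=\lambda(\cdot\mid\cG_{t-1})$. Define functions on $\cX$ by
$$
\ip{f}{\nu_t}=\sum_{k\in G_t}f(z_k)\quad\text{for all }f,\qquad\bar\nu_t=E_P[\rho_t\nu_t],\qquad\xi_t=\nu_t-\bar\nu_t .
$$
Then $\|\xi_t\|_1\le10\ell$ and $\EE[\xi_t\mid\cG_{t-1}]=0$, and $\xi_u$ is $\cG_{t-1}$-measurable for $u\le t-2$. Thus the $\xi_t$ with $t$ of a fixed parity are martingale differences. For $0\le j<L$ let
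$$
\Pi_jf=\sum_{|I|=2^{-j}}2^j\ip{f}{h_I}h_I .
$$
On an interval of level $j$, $|\Pi_jf|$ is at most the average of $|f|$.

For $s=s_0,2s_0,4s_0,\dots$ with $s<L$, the \emph{band} $s$ consists of the levels $s\le j<\min(2s,L)$. Let $R_s$ and $\alpha_s$ be given by Lemma~\ref{lpoly} with $d=\lfloor s/(10\log_2\ell)\rfloor\ge1$. Put
$$
p=\frac1{4\log_2L},\qquad\tau_s=\lceil L\LL^{11}/s\rceil,\qquad T_j=\tau_s2^j\quad\text{for $j$ in band $s$}.
$$
Put also $\tau=\lceil L\LL^{11}\rceil$ and $T_j'=\tau2^j$ for $0\le j<L$. Then
\begin{equation}\label{param}
0\le R_s\le2^{1+s/10},\qquad(p\alpha_s)^2\tau_s\gg\LL^8 .
\end{equation}

\emph{Step 2: The main bias.} Fix $t$, a band $s$ and a parity $i\in\{0,1\}$. For $j$ in the band let $U_j$ be the set of $u\ge1$ of parity $i$ with $T_j\le t-u<2T_j$. These sets are disjoint. For $u\in U_j$ put
$$
\gamma_{t,u}=-\frac{\Pi_j\xi_u}{p\ell\alpha_sT_j}.
$$
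Add up these functions in increasing order of $u$. Let $S_{t,u}$ be the set of $y\in\cX$ at which some partial sum before $u$ exceeds $1/2$ in modulus. This set is $\cG_{u-1}$-measurable. Define the stopped sum
$$
g=g_{t,s,i}=\sum_u\gamma_{t,u}\one_{\cX\setminus S_{t,u}},
$$
which is $\cG_{t-1}$-measurable. By \eqref{param} we have $\|\gamma_{t,u}\|_\infty\le10/(p\alpha_s\tau_s)\le1/2$, so all stopped partial sums are bounded by $1$. Moreover $\|\gamma_{t,u}\|_1\le10/(p\alpha_sT_j)$, and the squares of these bounds add up to at most $2^{-s}$. Hence, however the $\rho_t$ are defined, Lemma~\ref{lmart} applies to $g$ under $\PP$ with $\beta=2^{-s/2}$.

Let $R_{s,i}=R_s((g(z_k))_{k\in G_t^\circ})$. Let $\mathcal A$ consist of the sure event and of all events $\{r_k\ge v\}$ and $\{|X_I|\ge v\}$ for the group $G_t$. We call $t$ \emph{typical} if, on the current atom of $\cG_{t-1}$,
\begin{gather}
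\big|E_\lambda[R_{s,i}\mid\cE_{m_t+\ell}]-1\big|\le2^{-s/4},\label{typ1}\\
\Big|E_P[R_{s,i}\one_E\mid z_k=y]-\big(1+\alpha_sg(y)\one_{G_t^\circ}(k)\big)P(E\mid z_k=y)\Big|\le2^{-s/4}\label{typ2}
\end{gather}
hold for all $s,i$ and all $E\in\mathcal A$, $k\in G_t$, $y\in\cX$.

With $\PP$-probability $1-o(1)$ all $t$ are typical. To see this, choose in advance one atom from each class in Lemma~\ref{lind}(b). For such an atom, let $\pi$ be the law of the $z_{k'}$ with $k'\in G_t^\circ\setminus\{k\}$, conditioned on $z_k=y$ and then restricted to $E$. By Lemma~\ref{lind}(a), $\pi$ satisfies the hypothesis of Lemma~\ref{lmart}. If $k\notin G_t^\circ$, take $Q=R_s$. Otherwise write $R_{s,i}=Q_0+g(y)Q_1$, where $Q_0(0)=1$ and $Q_1(0)=\alpha_s$, and treat $Q_0$ and $Q_1$ separately. With $v=L^{3/2}$, the error in Lemma~\ref{lmart} is $O(L^{5/2}2^{-2s/5})=o(2^{-s/4})$. The failure probability is $2e^{-L^3/2}$, while there are only $e^{O(L^2)}$ cases. Passing from the chosen atom to any other atom of its class costs $O(N^{-8})$, whatever $g$ is. This proves \eqref{typ2}, and \eqref{typ1} follows in the same way without conditioning.\\

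\emph{Step 3: The correction, and the definition of $\rho_t$.} For typical $t$ let
$$
\rho_t'=\sum_{s,i}\frac{pR_{s,i}}{E_\lambda[R_{s,i}\mid\cE_{m_t+\ell}]},\qquad p_0=1-\sum_{s,i}p\ge\frac12 .
$$
Since $2^{-s/4}\le L^{-5}$, it follows from \eqref{typ1}, \eqref{typ2} and Lemma~\ref{lind}(a) that
$$
E_P[\rho_t'\nu_t]=\text{const}+\sum_{s,i}p\ell\alpha_sg_{t,s,i}+\varphi_t,
$$
where $\varphi_t$ has mean zero on $\cX$ and $|\varphi_t|\le1$. We still have to cancel $\varphi_t$, the levels below $s_0$, and the error caused by stopping. For every $t$ define
\begin{gather*}
\zeta_t=\sum_{j\ge s_0}\frac1{T_j}\sum_{T_j\le t-u<2T_j}\one_{S_{t,u}}\Pi_j\xi_u,\qquad\eta_t=\zeta_t+\sum_{j<s_0}\Pi_j\xi_t,\\
\psi_t=\sum_{j\ge0}\frac1{T_j'}\sum_{T_j'\le t-u<2T_j'}\Pi_j\eta_u .
\end{gather*}
Call $t$ \emph{regular} if it is typical and $\|\psi_t\|_\infty\le\sqrt\ell/4$. This event belongs to $\cG_{t-1}$. If $t$ is not regular, put $\rho_t=1$.

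If $t$ is regular, then $g^*=-(\psi_t+\varphi_t)/(p_0\sqrt\ell)$ has mean zero and is bounded by $1$. Let $R^*$ be the polynomial of Lemma~\ref{lpoly} with $d=1$, evaluated at $(g^*(z_k))_{k\in G_t^\circ}$, and put
$$
\rho_t=\rho_t'+\frac{p_0R^*}{E_\lambda[R^*\mid\cE_{m_t+\ell}]} .
$$
This polynomial has degree at most two. So by Lemma~\ref{lind}(a) the denominator is $1+O(N^{-6})$, and
$$
E_P[R^*\mid z_k=y]=1+\ell^{-1/2}g^*(y)\one_{G_t^\circ}(k)+O(N^{-6}).
$$
Consequently, for regular $t$,
\begin{equation}\label{drift}
\bar\nu_t=\text{const}-\sum_{j\ge s_0}\frac1{T_j}\sum_{T_j\le t-u<2T_j}\Pi_j\xi_u+\zeta_t-\psi_t+O(N^{-5}).
\end{equation}
The measure $\PP$ is now defined. Note that always $\rho_t\le N$.\\

\emph{Step 4: Deviation bounds.} Let $E\in\mathcal A$ and $a=P(E\mid z_k=y)$. For regular $t$ we have, by \eqref{param} and \eqref{typ2},
\begin{align*}
E_P[R_{s,i}\one_E\mid z_k=y]&\le2a+\min(2^{-s/4},2^{1+s/10}a)\ll a^{1/2},\\
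E_P[R^*\one_E\mid z_k=y]&\le\min(3,2\ell a)\ll a^{1/\LL}.
\end{align*}
Thus for every $t$, regular or not,
\begin{equation}\label{transfer}
\PP(E,\ z_k=y\mid\cG_{t-1})\ll N^{-1}P(E\mid z_k=y)^{1/\LL}.
\end{equation}
Let $f$ be $\cG_{t-1}$-measurable and $Y=\ip{f}{\nu_t}$. From $e^x\le1+x+x^2e^{|x|}$ we get
\begin{equation}\label{mgf}
\EE\big[e^{\kappa\ip{f}{\xi_t}}\mid\cG_{t-1}\big]\le\exp\Big(\kappa^2\,\EE\big[Y^2e^{|\kappa Y|}\mid\cG_{t-1}\big]\Big).
\end{equation}
For a small $c>0$, the expectation on the right is $O(\LL^6L|I|)$ in each of the following cases:
\begin{enumerate}
\item[(A)] $|f|\le1$, $f$ is supported on a dyadic $I$ of level at least $s_0$, and $|\kappa|\le c\LL^{-2}$;
\item[(B)] $f=h_I$, where $I$ has level less than $s_0$, and $|\kappa|\le c\LL^{-3}L^{-1/2}$.
\end{enumerate}
In case (A), the last point falling into $I$ shows that
$$
Y^2e^{|\kappa Y|}\le\sum_{k\in G_t:\ z_k\in I}(r_k+1)^2e^{|\kappa|(r_k+1)},
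$$
and we apply \eqref{transfer} and Lemma~\ref{lind}(c). In case (B), summing \eqref{transfer} over $y$ and using Jensen's inequality shows that $|Y|\ge v$ has probability $\ll\exp(-c'v/(\LL^2b_I))$. So for a large constant $C$ the values $|Y|>C\LL^3b_I$ contribute at most $L^{-20}\le|I|$. The remaining values contribute $\ll\LL^6b_I^2\min(1,L|I|)=\LL^6L|I|$, because $Y\ne0$ has probability $\ll L|I|$.

Now let $f_u$ be deterministic functions with $|f_u|\le1$. Suppose that they are all as in (A), or that they are all multiples of functions as in (B), with intervals $I_u$. Let $\Gamma\ge\sum_u\|f_u\|_\infty^2|I_u|$, where $\Gamma\ge1$ in case (A) and $\Gamma\ge L$ in case (B). Apply \eqref{mgf} with $\kappa=\pm c/(\LL^3\sqrt\Gamma)$ to each parity. We find that with probability at least $1-N^{-20}$,
\begin{equation}\label{dev}
\Big|\sum_u\ip{f_u}{\xi_u}\Big|\ll\LL^3L\sqrt\Gamma .
\end{equation}
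We will use this for fewer than $N^{10}$ sums, so we may assume that it holds for all of them.

Next we show that stopping is rare. Fix $t,s,i$, a point $y$ and a cutoff $u_0$, and let $I_j$ be the interval of level $j$ containing $y$. Put
$$
a_j=\sum_{u\in U_j,\ u\le u_0}\gamma_{t,u}(y)=\frac{\pm1}{p\ell\alpha_s\tau_s}\sum_{u\in U_j,\ u\le u_0}\ip{h_{I_j}}{\xi_u}.
$$
Let $(v_j)$ be a unit vector. Since the $U_j$ are disjoint, \eqref{dev} applies with $\Gamma=\tau_s$, and \eqref{param} gives $|\sum_jv_ja_j|\ll1/\LL$. Let $(v_j)$ run through a $1/2$-net of the sphere with at most $5^L$ elements. We obtain $\sum_ja_j^2\ll\LL^{-2}$ for all $t,s,i,y,u_0$.

Write $A_j=\sum_{u\in U_j}\gamma_{t,u}$. If $u\in U_j$, then each partial sum before $u$ equals $\sum_{n>j'}A_n+O(1/\LL)$ for some $j'\ge j$. So at every point of $S_{t,u}$ one of the sums $\sum_{j<n\le j''}A_n$ exceeds $1/8$ in modulus. On an interval of level $j$ these sums form a dyadic martingale in $y$. Its increments have predictable moduli, and $\sum A_n^2\ll\LL^{-2}$ everywhere. The maximal inequality for the supermartingales $\exp(\kappa\sum A_n-\kappa^2\sum A_n^2/2)$ bounds the proportion of such points by $2e^{-c\LL^2}$. Hence, for $T_j\le t-u<2T_j$,
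\begin{equation}\label{rare}
\text{$S_{t,u}$ has density at most $L^{-20}$ in every dyadic interval of level $j$.}
\end{equation}

We deduce the following. If $f_t$ are deterministic, $|f_t|\le1$ and $\sum_t\|f_t\|_1\le L^2$, then on the event \eqref{rare}, up to probability $N^{-20}$,
\begin{equation}\label{zeta}
\Big|\sum_t\ip{f_t}{\zeta_t}\Big|\le1 .
\end{equation}
Indeed, replace $S_{t,u}$ by the empty set whenever it violates \eqref{rare}. The sum becomes $\sum_u\ip{F_u}{\xi_u}$ with
$$
F_u=\sum_{j\ge s_0}\frac1{T_j}\sum_{T_j\le t-u<2T_j}\Pi_j(\one_{S_{t,u}}f_t).
$$
The function $F_u$ is $\cG_{u-1}$-measurable, $\|F_u\|_\infty\le L^{-19}$, and $\sum_u\|F_u\|_1\le L^3$. By the Cauchy--Schwarz inequality and \eqref{transfer}, the conditional second moment of $\ip{F_u}{\nu_u}$ is $\ll L^2\|F_u\|_\infty\|F_u\|_1$. These bounds add up to $O(L^{-14})$. Now \eqref{mgf} with $\kappa=\pm L^2$, applied to each parity, gives \eqref{zeta}.\\

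\emph{Step 5: The discrepancy.} By definition, $\psi_t(y)$ is $\tau^{-1}$ times a signed sum over $j$ of the quantities $\sum_u\ip{h_{I_j}}{\eta_u}$, where $u$ takes at most $\tau2^j$ values. From \eqref{dev} with $\Gamma=\tau$ and from \eqref{zeta} we get
$$
\|\psi_t\|_\infty\ll\tau^{-1}\big(s_0\LL^3L\sqrt\tau+L\big)\ll\sqrt L\,\LL^{-3/2}.
$$
So with probability $1-o(1)$ all $t$ are regular, and \eqref{drift} holds throughout.

Let $f=\one_{[0,a)}-a$ with $a\in\cX$. For $m\ge0$ let $\omega(T,m)$ be the proportion of the integers in $[T,2T)$ which exceed $m$. Summing $\nu_t=\xi_t+\bar\nu_t$ over $t\le n$ and using \eqref{drift}, we obtain
\begin{align*}
\sum_{t\le n}\ip{f}{\nu_t}&=\sum_{u\le n}\sum_{j\ge s_0}\omega(T_j,n-u)\ip{\Pi_jf}{\xi_u}\\
&\quad+\sum_{u\le n}\sum_{j\ge0}\omega(T_j',n-u)\ip{\Pi_jf}{\eta_u}+O(1).
\end{align*}
Each $\Pi_jf$ is a multiple of the Haar function of level $j$ whose interval contains $a$. Any sum of consecutive $\Pi_jf$ is bounded by $1$, being a difference of two conditional expectations of an indicator function.

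Within a band $s$ the weights $\omega(T_j,n-u)\in[0,1]$ increase with $j$. By partial summation, $f_u=\sum_j\omega(T_j,n-u)\Pi_jf$ is bounded by $1$. It is supported on an interval of level $j$, where $j$ is the first level of the band with nonzero weight. Each $j$ arises in this way for at most $2T_j$ values of $u$. Thus \eqref{dev} applies with $\Gamma=2s\tau_s\ll L\LL^{11}$, and the band contributes $O(L^{3/2}\LL^{17/2})$.

In the second sum, the terms involving $\xi_u$ contribute $O(L^{3/2}\LL^{17/2})$ for each $j<s_0$, by \eqref{dev} with $\Gamma=2\tau$. The terms involving $\zeta_u$ contribute at most $L$ in total, by \eqref{zeta}. There are $O(\LL)$ bands and $O(\LL)$ levels below $s_0$.

Passing from $z_k$ to $\{n_kx\}$ costs $O(1)$, and the indices outside complete groups cost $O(\ell)$. So there is an event in $\cE_N$, of $\PP$-probability at least $1/2$, on which
\begin{equation}\label{epoch}
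\Big|\sum_{\sqrt N<k\le m}\big(\one_J(\{n_kx\})-|J|\big)\Big|\ll L^{3/2}\LL^{19/2}
\end{equation}
for all $m\le N$ and all intervals $J\subset[0,1]$.\\

\emph{Step 6: Conclusion.} Let $N_r=2^{2^r}$. Start with $\mu=\lambda$ on $\cE_{N_{r_0}}$ for a large $r_0$. Extend $\mu$ from $\cE_{N_{r-1}}$ to $\cE_{N_r}$ by using, on each atom, the measure $\PP$ conditioned on the event just found. The bounds \eqref{epoch} grow geometrically in $r$, so \eqref{upper} holds $\mu$-almost everywhere.

Each conditioning multiplies the density by at most $2$, and each group of $5\ell$ indices multiplies it by at most $N=2^{\ell/C_0}$. Groups with $m_t\ge m$ do not affect $\PP$ on $\cE_m$. Therefore the density of $\mu$ on $\cE_m$ is $\ll2^{m/C_0}$. Let $J$ be a dyadic interval whose length lies between those of the atoms of $\cE_m$ and $\cE_{m-1}$. Then $|J|\ll q^{-m}$, and so
$$
\mu(J)\ll|J|^{1-1/(C_0\log_2q)} .
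$$
Since $C_0$ can be taken arbitrarily large, the mass distribution principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Fix $k_1$ and $h_1,h_2,h_3$, and let $k$ be the largest index with a nonzero coefficient. Conditioning on the other terms, we see that the inequality in $\mathbf T$ fails with probability $\ll4^{k_1-k}(k_1^{-A}+4^{-k_1})$. Sum over the indices with nonzero coefficients and over the $O(k_1^{3B})$ choices of the $h_i$. For $A=3B+2$ the result is $O(k_1^{-2})$. Hence $\mathbf T$ holds almost surely by the Borel--Cantelli lemma.

Let $\Delta=c_2L^{3/2}\LL^{-3}$ with a small absolute $c_2$. Suppose that $nD_n(x)\le\Delta/4$ for all $n\le3N$, and round $\{x\}$ to a multiple $x'$ of $4^{-4N}$. Then both $(n_kx')_{k\le N}$ and $(n_kx')_{2N<k\le3N}$ are $\Delta$-uniform. We show that for each fixed $x'$ this has probability at most $2e^{-16N}$. A union bound over $x'$ and the Borel--Cantelli lemma then prove the theorem.

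Suppose first that $hx'$ is within $4^{-N-3}$ of an integer for some $1\le h\le\sqrt N$. Then the first $N$ points lie in $h$ arcs of total length $1/16$, so they are not $\Delta$-uniform. Otherwise, for $k>2N$, the first $\sqrt N$ Fourier coefficients of the law of $\{n_kx'\}$ are $O(4^{-N})$. By the Erd\H os--Tur\'an inequality, each arc $J$ has probability $|J|+O(N^{-1/2})$.

Take $M=2^{-11}L$, fix a shift, and reveal the dyadic arcs containing the points with $2N<k\le3N$ one level at a time. At a level $L/8<j\le L/4$ the points choose independently between the two halves of their current arcs, with probabilities in $[1/3,2/3]$. Pair the $j$-boxes which have the same indices and whose arcs are halves of one dyadic arc. Over all these levels there are $128N$ pairs. Call a pair \emph{balanced} if both counts are within $\ve\sqrt M$ of $M$.

A balanced pair contains at least $M$ points. For a pair with so many points, each value of the count in its first box has conditional probability $O(M^{-1/2})$. So for a small absolute $\ve$ every pair is balanced with probability at most $1/4$, conditionally on the earlier levels and on the other pairs of its level. By the Azuma--Hoeffding inequality, with probability at least $1-e^{-16N}$ at most half of all pairs are balanced. In that case $\sum_j\sigma_j\gg L^{3/2}$.

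By Fubini's theorem and Markov's inequality, with probability at least $1-2e^{-16N}$ the last bound holds for at least half of all shifts. If $c_2$ is small, Lemma~\ref{lbox} then shows that the points are not $\Delta$-uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
Write $h=\max|h_i|$. Suppose that for some $C$ all trinomials satisfy
\begin{equation}\label{liou}
|h_1+h_2\theta^m+h_3\theta^n|\ge(2h)^{-C}e^{-Cn}.
\end{equation}
We claim that a sum of $r\le3$ nonzero terms $h_i\theta^{k_i}$, with distinct exponents of which $k$ is the largest, has modulus at least $\theta^k(2h)^{-C_r}$. This is clear for $r=1$. If the smallest exponent is below $k-C'\log2h$, with $C'$ large, then its term is negligible and we use induction. Otherwise we divide by the smallest power of $\theta$ and apply \eqref{liou}. The claim implies $\mathbf T$.

For an algebraic $\theta$ which is not a root of a trinomial, \eqref{liou} is Liouville's inequality~\cite[Appendix A]{bug}.

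For the metric statement, note that a trinomial has at most one positive critical point, unless it is constant. So the set of $\theta>1$ where its modulus is below $\ve<1$ consists of at most two intervals. Suppose that one of them contains $\theta$, $\theta e^t$ and $\theta e^{2t}$, with $0<t\le1$. Solving the Vandermonde system with nodes $1,e^{mt},e^{nt}$ gives $1\le h\le16\ve/t^2$. Hence, within a bounded range of $\theta$, the intervals have length $O(\sqrt\ve)$.

There are $O(K^4)$ trinomials with $\max(h,n)=K$. Taking $\ve=K^{-A}$, we see that the set of $\theta$ which lie in infinitely many of the intervals has dimension at most $10/A$. Every transcendental $\theta$ outside this set satisfies \eqref{liou}. It remains to let $A\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th4}]
If $x\in E_\theta$, then $(x\theta^k)_{k\le N}$ is $\Delta_N$-uniform for all large $N$.

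Let $\theta$ be algebraic. Consider the set of $x\in[-R,R]$ for which this holds for all $N\ge R$. The sequences $(x\theta^k)$ satisfy a fixed linear recurrence with integer coefficients. By Lemma~\ref{lrec}, for every $\eta>0$ and large $N$, a $\theta^{-N}$-separated subset of this set has at most $e^{\eta N}$ elements. So the set has Hausdorff dimension zero, and $E_\theta$ is covered by countably many such sets.

For the second assertion let $U_R$ be the set of $\theta>1$ for which there is an $N\ge R$ such that $(x\theta^k)_{k\le N}$ is not $\Delta_N$-uniform for any $x\in[1/R,R]$. Being $\Delta_N$-uniform is a closed condition, so $U_R$ is open by compactness. Since $E_\theta=-E_\theta$ and $0\notin E_\theta$, the set $E_\theta$ is empty for $\theta\in\bigcap_{R\ge1}U_R$. It remains to show that $U_R$ is dense.

Fix a rational $\theta_0=a/b>1$, and consider the numbers
$$
\theta=\theta_0(1+\delta),\qquad\delta=i\theta_0^{-3N/4},\qquad i=0,1,\dots,\lfloor\theta_0^{N/12}\rfloor .
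$$
Suppose that none of them is in $U_R$. Then for each of them there is an $x\in[1/R,R]$ for which $Y_k=x\theta^k$, $k\le N$, is $\Delta_N$-uniform. We have
$$
Y_k=x\theta_0^k(1+k\delta)+O\big(N^2\theta_0^{-N/3}\big),
$$
and thus $|a^2Y_k-2abY_{k+1}+b^2Y_{k+2}|\le1/N$ for large $N$.

If two of these sequences differed by less than $1$ at both $k=N-1$ and $k=N$, then their ratios $\theta=Y_N/Y_{N-1}$ would differ by $O(\theta_0^{-N})$, which is not the case. So we have a family of more than $\theta_0^{N/12}$ sequences as in Lemma~\ref{lrec}. For large $N$ this is impossible. Hence $U_R$ contains points arbitrarily close to $\theta_0$, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abss} C.~Aistleitner, V.~Becher, A.-M.~Scheerer and T.~Slaman, On the construction of absolutely normal numbers, \emph{Acta Arith.} 180 (2017), 333--346.

\bibitem{abt} C.~Aistleitner, I.~Berkes and R.~Tichy, Lacunary sequences in analysis, probability and number theory, arXiv:2301.05561.

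\bibitem{af} C.~Aistleitner and K.~Fukuyama, Extremal discrepancy behavior of lacunary sequences, \emph{Monatsh. Math.} 177 (2015), 167--184.

\bibitem{bug} Y.~Bugeaud, \emph{Approximation by algebraic numbers}, Cambridge University Press, 2004.

\bibitem{dt} M.~Drmota and R.~F.~Tichy, \emph{Sequences, discrepancies and applications}, Lecture Notes in Math. 1651, Springer, 1997.

\bibitem{dfgr} R.~Dwivedi, O.~N.~Feldheim, O.~Gurel-Gurevich and A.~Ramdas, The power of online thinning in reducing discrepancy, \emph{Probab. Theory Related Fields} 174 (2019), 103--131.

\bibitem{fuku} K.~Fukuyama, The law of the iterated logarithm for discrepancies of $\{\theta^nx\}$, \emph{Acta Math. Hungar.} 118 (2008), 155--170.

\bibitem{hal} G.~Hal\'asz, On Roth's method in the theory of irregularities of point distributions, in \emph{Recent progress in analytic number theory}, Vol.~2, Academic Press, 1981, 79--94.

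\bibitem{hl} R.~Hofer and G.~Larcher, The exact order of discrepancy for Levin's normal number in base 2, arXiv:2205.01566.

\bibitem{kor} N.~M.~Korobov, Numbers with bounded quotient and their applications to questions of Diophantine approximation, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 19 (1955), 361--380.

\bibitem{lei} Y.~Lei, Tusn\'ady's problem and online two-sample thinning, arXiv:2611.08455.

\bibitem{lev75} M.~B.~Levin, On the uniform distribution of the sequence $\{\alpha\lambda^x\}$, \emph{Math. USSR-Sb.} 27 (1975), 183--197.

\bibitem{lev99} M.~B.~Levin, On the discrepancy estimate of normal numbers, \emph{Acta Arith.} 88 (1999), 99--111.

\bibitem{mrrw} R.~J.~McEliece, E.~R.~Rodemich, H.~Rumsey and L.~R.~Welch, New upper bounds on the rate of a code via the Delsarte--MacWilliams inequalities, \emph{IEEE Trans. Inform. Theory} 23 (1977), 157--166.

\bibitem{nik} A.~Nikolov, Tighter bounds for the discrepancy of boxes and polytopes, \emph{Mathematika} 63 (2017), 1091--1113.

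\bibitem{phil} W.~Philipp, Limit theorems for lacunary series and uniform distribution mod 1, \emph{Acta Arith.} 26 (1975), 241--251.

\bibitem{rog} B.~A.~Rogozin, An estimate for concentration functions, \emph{Theory Probab. Appl.} 6 (1961), 94--97.

\bibitem{schm} W.~M.~Schmidt, Irregularities of distribution VII, \emph{Acta Arith.} 21 (1972), 45--50.

\bibitem{stef} E.~Stefanescu, The dispersion of dilated lacunary sequences, with applications in multiplicative Diophantine approximation, arXiv:2406.19802.

\bibitem{tao} T.~Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, \emph{Forum Math. Pi} 4 (2016), e8.

\bibitem{tem} V.~N.~Temlyakov, An inequality for trigonometric polynomials and its application for estimating the entropy numbers, \emph{J. Complexity} 11 (1995), 293--307.

\bibitem{wei} Z.~Wei, Tight bounds for Tusn\'ady's problem in the plane, arXiv:2610.08130.

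\end{thebibliography}

\end{document}
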